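\documentclass[10pt]{article}
\usepackage{a4}
\usepackage{amsfonts,amssymb,amsmath,amsthm}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{application}[theorem]{Application}
\newcommand{\F}{\mathbb{F}}
\newcommand{\T}{\mathbb{T}}
\newcommand{\OO}{\mathcal{O}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\SL}{\mathrm{SL}}
\title{Stationary measures on tori in positive characteristic}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle
\begin{abstract}
A ratio set argument from sum-product theory is used to classify the stationary measures and orbit closures of strongly irreducible random walks on $(\F_q((t^{-1}))/\F_q[t])^d$, and to prove an analogue in positive characteristic of the equidistribution theorem of Bourgain, Furman, Lindenstrauss and Mozes.
\end{abstract}

\section{Introduction}

Let $\mu$ be a finitely supported probability measure on the automorphism group of a compact abelian group $X$, and let $\Gamma$ be the group generated by its support. The random walk started at $x\in X$ has distribution
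$$\nu_n:=\mu^{*n}*\delta_x$$
at time $n$, and a probability measure $\nu$ on $X$ is \emph{stationary} if $\mu*\nu=\nu$.

A basic problem, going back to Furstenberg \cite{Fu2}, is to decide when all stationary measures are $\Gamma$-invariant, and to describe these measures and the limits of $\nu_n$. A linear group is \emph{strongly irreducible} if all its subgroups of finite index are irreducible. For such groups acting on the real torus, orbit closures were determined by Guivarc'h and Starkov \cite{GS} and Muchnik \cite{Mu}. Bourgain, Furman, Lindenstrauss and Mozes \cite{BFLM} then proved the following theorem under a proximality assumption, which He and de Saxc\'e \cite{HS} removed.

\begin{theorem}\label{thm:BFLM}
Let $X=\mathbb{R}^d/\mathbb{Z}^d$ with $d\geq2$, and let $\Gamma\subseteq\SL_d(\mathbb{Z})$ be strongly irreducible on $\mathbb{R}^d$. There are $C,\lambda>0$ such that, if $|\widehat{\nu_n}(a)|\geq\delta$ with $a\neq0$, $0<\delta<1/2$ and $n\geq C\log(\|a\|/\delta)$, then $x$ is within $e^{-\lambda n}$ of a rational point of denominator at most $(\|a\|/\delta)^C$.
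\end{theorem}

The qualitative counterpart is due in this generality to Benoist and Quint \cite{BQ}.

\begin{theorem}\label{thm:BQ}
Under the same hypotheses, Haar measure is the only non-atomic stationary measure.
\end{theorem}

The present paper concerns positive characteristic. Let $q$ be a power of any prime $p$, and put
$$\OO=\F_q[t],\quad k=\F_q(t),\quad K=\F_q((t^{-1})),\quad \T=K/\OO,\quad X=\T^d.$$
The group $\GL_d(\OO)$ acts on $X$, whose dual group is $\OO^d$. The literal translations of Theorems \ref{thm:BFLM} and \ref{thm:BQ} are false, because $k$ has subfields of finite index. For example, a Zariski dense subgroup of $\SL_d(\F_q[t^2])$ preserves the infinite closed subgroup of points which involve only even powers of $t$.

Rigidity in positive characteristic has been studied for commuting automorphisms by Einsiedler \cite{Ei}, and for diagonal actions by Einsiedler, Lindenstrauss and Mohammadi \cite{ELM}. Subfields are also a main difficulty for random walks on congruence quotients; see Bradford \cite{Br}, Longo and Salehi Golsefidy \cite{LS}, and the recent discussion by Becker and Breuillard \cite{BB}. We know of no earlier version of Theorem \ref{thm:BFLM} or \ref{thm:BQ} over a function field, even for $d=2$. The first main result says that closed subgroups are the only new obstruction.

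\begin{theorem}\label{thm:main}
Let $d\geq2$ and let $\mu$ be a finitely supported probability measure on $\GL_d(\OO)$. Suppose that $\Gamma$ is strongly irreducible on $K^d$. Then:
\begin{enumerate}
\item[(i)] Every stationary measure on $X$ is $\Gamma$-invariant. Every ergodic one is a finite average of Haar measures on cosets of closed subgroups.
\item[(ii)] The closure of every $\Gamma$-orbit is a finite union of cosets of closed subgroups.
\item[(iii)] Haar measure is the only non-atomic stationary measure if and only if no subgroup of finite index in $\Gamma$ preserves an infinite proper closed subgroup of $X$.
\end{enumerate}
\end{theorem}

Once subfields are excluded, Theorem \ref{thm:BFLM} holds with bounds of the same shape as over the reals.

\begin{theorem}\label{thm:quant}
Let $\mu$ be a finitely supported probability measure on $\GL_d(\OO)$. Suppose that every subgroup of finite index in $\Gamma$ is absolutely irreducible and that its traces generate the field $k$. Then there are $C,\lambda>0$ with the following property. If $x\in X$, $a\in\OO^d\setminus\{0\}$, $0<\delta<1/2$ and
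$$|\widehat{\nu_n}(a)|\geq\delta\quad\text{for some }n\geq C\log(\|a\|/\delta),$$
then some nonzero $Q\in\OO$ satisfies
$$|Q|\leq(\|a\|/\delta)^C,\qquad\|Qx\|\leq e^{-\lambda n}.$$
In particular, $\nu_n$ converges to Haar measure for every $x\notin(k/\OO)^d$.
\end{theorem}

\subsection{Some remarks concerning Theorems \ref{thm:main} and \ref{thm:quant}}

The key idea comes from the sum-product estimate of Roche-Newton \cite{RN} for general finite fields, which builds on work of Katz and Shen \cite{KS} and Bourgain, Katz and Tao \cite{BKT}. A set of ratios of differences is either closed under the field operations, or misses an element $\xi$ which is one operation away from it. In the first case it is a subfield. In the second, a sum $S+\xi B$ has no repetitions.

Here this dichotomy shows that an exponentially large set of polynomials of degree at most $\ell$, if it generates $k$ at all, produces every polynomial of that degree in a number of operations independent of $\ell$. That statement takes the place of the discretised projection and sum-product theorems used in \cite{BFLM,HS}.

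The constants in Theorem \ref{thm:quant} depend on $\mu$ and are not made explicit, since Lemma \ref{lem:escape} uses compactness. Nothing is claimed about quotients of semisimple groups by lattices, which are also treated in \cite{BQ}.

\subsection{Notation}

On $K$ put $|y|=q^{\deg y}$. The norm and degree of a vector or matrix are the largest of those of its entries. The norm of a point of $\T^d$ is the least norm of a lift. Write $\OO_h$ for the polynomials of degree less than $h$.

Let $\chi(y)=\exp(2\pi i\,\mathrm{Tr}_{\F_q/\F_p}(y_{-1})/p)$, where $y_{-1}$ is the coefficient of $t^{-1}$. Frequencies are rows, points are columns, and $\widehat\nu(a)=\int\chi(ay)\,d\nu(y)$. The annihilator of $V\subseteq\OO^d$ is $V^\perp$. Thus $(\OO_h^d)^\perp=\{y:\|y\|<q^{-h}\}$. Subspaces and dimensions are over $\F_p$ unless another field is named. The letters $c,C$ denote positive constants which may change from line to line.

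\subsection{Acknowledgements}

Several other ideas are borrowed. The use of nested large spectra follows Bourgain, Glibichuk and Konyagin \cite{BGK}. Steps 3 and 4 of the main argument adapt the second phase of \cite{BFLM}, with the drift function ending used in \cite{HS2}. The $3/2$ argument in Lemma \ref{lem:field} is a linear form of an argument of Freiman; compare \cite{BSZ}. Subspaces which grow little under multiplication by $t$ also appear in work of Bloom \cite{Bl}.

\section{Preliminary results}

The first lemma combines the Balog--Szemer\'edi--Gowers theorem \cite{TV} with the polynomial Freiman--Ruzsa theorem of Gowers, Green, Manners and Tao \cite{GGMT}.

\begin{lemma}\label{lem:PFR}
Let $S,S'$ be subsets of a finite $\F_p$-vector space, and let $M\geq1$. Suppose that $|S'|\leq M|S|$ and that $u-u'\in S'$ for at least $|S|^2/M$ pairs $(u,u')\in S^2$. Then there is a subspace $V$ with $|V|\leq|S|$, one of whose cosets contains at least $(2M)^{-C}|S|$ elements of $S$. Here $C$ depends only on $p$.
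\end{lemma}

Next is Razmyslov's theorem on central polynomials (see \cite[\S1.4]{Ro}).

\begin{lemma}\label{lem:central}
For every central simple algebra $E$ there is a multilinear noncommutative polynomial with integer coefficients whose values on $E$ are central and not all zero.
\end{lemma}

The following facts are due to Furstenberg \cite{Fu1} and to Furstenberg and Kifer. See \cite[Chapter 4]{BQbook} for arbitrary local fields.

\begin{lemma}\label{lem:Furst}
Let $K'$ be a local field.
\begin{enumerate}
\item[(a)] An unbounded, strongly irreducible subgroup of $\SL_N(K')$ preserves no probability measure on projective space.
\item[(b)] Let $\mu$ be a probability measure on $\GL_N(K')$ with finite first moment, whose support acts irreducibly. Then $\frac1n\int\log(\|gy\|/\|y\|)\,d\mu^{*n}(g)$ tends to the top Lyapunov exponent, uniformly in $y\neq0$.
\end{enumerate}
\end{lemma}

The last two lemmas are essentially known, and short proofs are included. The first is a version for small fields of an argument of Flanders \cite{Fl}.

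\begin{lemma}\label{lem:Flanders}
Let $\mathcal L$ be a linear space of maps $V\to W$ between finite $\F_p$-vector spaces, all of rank at most $r$. Then some subspace $V'\subseteq V$ satisfies
$$\dim(V/V')+\dim\sum_{\xi\in\mathcal L}\xi(V')\leq4r.$$
\end{lemma}

\begin{proof}
Extend scalars to $\overline{\F}_p$, and let $\xi_0$ have the largest rank $r'$ in the extended space. Some minor of size $r'$ is a nonzero polynomial of degree $r'$. It vanishes to order at least $r'-r$ at each point of $\mathcal L$. By the Schwartz--Zippel lemma with multiplicities \cite{DKSS}, its average order of vanishing is at most $r'/p$. So $r'\leq2r$.

Every $\xi$ maps $\ker\xi_0$ into the image of $\xi_0$, as otherwise $\xi_0+z\xi$ has larger rank for generic $z$. Hence $\ker\xi_0$ satisfies the inequality over $\overline{\F}_p$. The left side is a submodular function of $V'$, so it has a unique largest minimiser. This is Galois invariant, and therefore defined over $\F_p$.
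\end{proof}

\begin{lemma}\label{lem:form}
Let $E_1$ be a central simple algebra of dimension $d_0^2$ over a field $Z_1$, spanned by a group $\Delta\subseteq E_1^\times$. Let $Z$ be the field generated by the reduced traces of $\Delta$, and let $F\subseteq Z$ be a subfield with $[Z_1:F]<\infty$. Then the $F$-span of $\Delta$ is central simple of dimension $d_0^2$ over $Z$.
\end{lemma}

\begin{proof}
The span is a finite-dimensional $F$-algebra $E$ with $Z_1E=E_1$. So it has no nonzero nilpotent ideal, and its centre $Z'$ is a subfield of $Z_1$. Thus $E$ is simple and $E\otimes_{Z'}Z_1=E_1$, which gives $Z\subseteq Z'$. For a basis $(\gamma_i)$ of $E_1$ in $\Delta$, the map $\xi\mapsto(\mathrm{trd}(\xi\gamma_i))_i$ embeds $E$ in $Z^{d_0^2}$. Hence $Z'=Z$.
\end{proof}

\section{Proof of Theorem \ref{thm:quant}}

A more general statement will be needed for Theorem \ref{thm:main}. Let $\Gamma\subseteq\GL_d(\OO)$ be finitely generated, and let $E\subseteq M_d(k)$ be its $k$-span. Call $\Gamma$ \emph{full} if the following hold:
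\begin{itemize}
\item $E$ is simple, and its centre $Z$ has only one place $\infty$ above the infinite place of $k$;
\item every subgroup of finite index in $\Gamma$ spans $E$ over every subfield of finite index in $Z$.
\end{itemize}
A full group is infinite, since $1$ does not span $E$ over the field of $p$-th powers in $Z$. Its reduced norms have no zeros or poles away from $\infty$, so they are roots of unity.

In this section $\Gamma$ is full. The measure $\mu$ has support generating $\Gamma$ and has a finite exponential moment for the word length; its support need not be finite. Fix $C_0$ such that an element with law $\mu^{*\ell}$ has word length at most $C_0\ell$ with probability at least $1-e^{-\ell}$. Elements of such length are called \emph{$\ell$-short}.

Fix an $\OO$-basis $w_1=1,w_2,\dots,w_N$ of the ring $\Lambda=E\cap M_d(\OO)$, and put $\Lambda_h=\sum_i\OO_hw_i$. Define $\rho:E\to M_N(k)$ by $w_i\xi=\sum_j\rho(\xi)_{ij}w_j$, so that $\rho(\Gamma)\subseteq\GL_N(\OO)$. For $v\in\OO^d$ define
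$$\pi_v:X\to\T^N,\qquad\pi_v(y)=(vw_iy)_{i\leq N}.$$
Then $\pi_v(gy)=\rho(g)\pi_v(y)$ for $g\in\Gamma$.

\begin{theorem}\label{thm:full}
There are $C,\lambda>0$ such that, if $|\widehat{\nu_n}(a)|\geq\delta$ with $a\neq0$, $0<\delta<1/2$ and $n\geq C\log(\|a\|/\delta)$, then some nonzero $v\in\OO^d$ satisfies
$$\|v\|\leq(\|a\|/\delta)^C,\qquad\|\pi_v(x)\|\leq e^{-\lambda n}.$$
\end{theorem}

Under the hypotheses of Theorem \ref{thm:quant}, Lemma \ref{lem:form} shows that $\Gamma$ is full with $E=M_d(k)$. Choose the $w_i$ to be a basis of $M_d(\F_q)$, and let $Q$ be a nonzero coordinate of $v$. Then $\|Qx\|\leq\|\pi_v(x)\|$. So it suffices to prove Theorem \ref{thm:full}.

\subsection{The ratio set argument}

In this subsection $Z$ is any global function field with a chosen place $\infty$. Let $L(\ell)$ be the space of functions with a pole of order at most $\ell$ at $\infty$ and no other pole. Then $|L(\ell)|\leq e^{C(\ell+1)}$ for $\ell\geq0$, and $L(\ell)=0$ for $\ell<0$. Fix $c_0>0$, let $\ell$ be large, and let
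$$B\subseteq L(\ell),\qquad|B|\geq e^{c_0\ell}.$$
The \emph{complexity} of an element of $Z$ is the least number of operations $+,-,\times,\div$ in a formula for it in terms of $B\cup\{0,1\}$. The word `bounded' means bounded in terms of $Z$, $\infty$ and $c_0$.

\begin{lemma}\label{lem:span}
Every element of the $\F_p$-span $U$ of $B$ has bounded complexity.
\end{lemma}

\begin{proof}
Start with $S_0=\{0\}$. Suppose that $\xi_1,\dots,\xi_i\in U$ have been chosen so that $S_i=\xi_1B+\dots+\xi_iB$ has $|B|^i$ elements. Put
$$R_i=\left\{\frac{s-s'}{b-b'}:s,s'\in S_i,\ b,b'\in B,\ b\neq b'\right\}.$$

\textbf{Case 1:} $(R_i\cap U)+B\subseteq R_i$. Since $0\in R_i$, it follows that $U\subseteq R_i$, and the process stops.

\textbf{Case 2:} There are $\xi\in R_i\cap U$ and $b\in B$ with $\xi_{i+1}:=\xi+b\notin R_i$. Then $S_i+\xi_{i+1}B$ has no repetitions, and the process continues.

Every $S_i$ lies in $L(2\ell)$, so Case 2 occurs a bounded number of times. By induction, the complexity of the elements of $R_i$ is bounded in terms of $i$.
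\end{proof}

\begin{lemma}\label{lem:field}
If $B$ generates the field $Z$, then every element of $L(\ell)$ has bounded complexity.
\end{lemma}

\begin{proof}
Assume that $1\in B$. By counting, some $a\in B$ has a pole of order $h\geq c\ell$. Put $F=\F_p(a)$, so that $[Z:F]\leq C\ell$. For each $F$-subspace $U\subseteq Z$ and each $j\geq0$,
\begin{equation}\label{eq:count}
\dim(U\cap L(j))\leq(j/h+1)\dim_FU.
\end{equation}
Indeed, take an $F$-linear relation between elements of $L(j)$, clear denominators, and divide by the highest power of $a$. This shows that a non-trivial $\F_p$-combination of them lies in $L(j-h)$. So $U\cap L(j-h)$ has codimension at most $\dim_FU$ in $U\cap L(j)$, and \eqref{eq:count} follows by iteration.

By \eqref{eq:count}, the $F$-spans of the product sets $B,B^2,B^4,\dots$ have $F$-dimension between $c\ell$ and $C\ell$. So for some bounded $m$, the $F$-span $W$ of $B^m$ has $F$-dimension $w$, while that of $B^{2m}$ has $F$-dimension less than $3w/2$. Consider the ratio set
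$$R(W)=\{y/y':y,y'\in W,\ y'\neq0\}.$$
For $\xi=y/y'$ in this set, $y'(W+\xi W)$ lies in the span of $B^{2m}$. Therefore
\begin{equation}\label{eq:32}
\dim_F(W+\xi W)<3w/2,
\end{equation}
and $\{z\in W:\xi z\in W\}$ has $F$-dimension greater than $w/2$. Given $\xi,\eta\in R(W)$, there is thus a nonzero $z\in W$ with $\xi z,\eta z\in W$. The identities
$$\xi-\eta=\frac{\xi z-\eta z}{z},\qquad\frac\xi\eta=\frac{\xi z}{\eta z}\quad(\eta\neq0)$$
show that $R(W)$ is a field. It contains $B$, so \eqref{eq:32} holds for every $\xi\in Z$.

Now let $0\neq\xi\in L(\ell)$. Choose an $F$-basis $u_1,\dots,u_w\in B^m$ of $W$. Let $Y$ be the $\F_p$-span of the elements $a^ju_i$ with $0\leq j<s$, so that $\dim Y=sw$. By \eqref{eq:count} and \eqref{eq:32},
$$\dim(Y+\xi Y)\leq\left(s+\frac{(m+1)\ell}{h}+1\right)\frac{3w}{2}<2sw$$
for some bounded $s$. Hence $Y\cap\xi Y\neq0$, and $\xi$ is a ratio of two elements of $Y$. These have bounded complexity, by Lemma \ref{lem:span} applied to $B^{m+s}$.
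\end{proof}

\begin{lemma}\label{lem:subfields}
The field $Z'$ generated by $B$ contains a member of a finite list of subfields of finite index in $Z$. The list depends only on $Z$, $\infty$ and $c_0$.
\end{lemma}

\begin{proof}
Fix a nonconstant $u\in Z$ whose only pole is $\infty$. If $1,u,\dots,u^{r-1}$ are independent over $Z'$, then $|B|^r\leq|L(\ell+Cr)|$. This fails for some bounded $r$. So $[Z:Z']\leq r[Z:\F_p(u)]$ is bounded.

Since $B$ has a nonconstant element, $\infty$ is the only place of $Z$ above its restriction to $Z'$. The genus of $Z'$ is at most that of $Z$. By Riemann--Roch, $Z'$ contains a nonconstant $z\in L(C)$. There are finitely many such $z$, and the fields $\F_p(z)$ form the list.
\end{proof}

\subsection{Estimates for the random walk}

\begin{lemma}\label{lem:escape}
Let $F\subseteq Z$ be a subfield of finite index. There are $C,\beta_F>0$ such that
$$\mu^{*n}(W)\leq Ce^{-\beta_Fn}$$
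for all $n$ and every proper affine $F$-subspace $W$ of $E$.
\end{lemma}

\begin{proof}
Let $\Gamma$ act on $E$ by left multiplication. Affine $F$-subspaces of $E$ correspond equivariantly to certain lines in the exterior algebra $V_*$ of $E\oplus F$. Take $\Gamma_1$ of finite index in $\Gamma$ with connected Zariski closure in $\GL_F(E)$.

The composition factors of $E\otimes_F\overline F$ are the standard representations of the matrix algebras $E\otimes_{Z,\sigma}\overline F$, where $\sigma$ runs over the $F$-embeddings of $Z$. On $\Gamma_1$ each is irreducible and has determinant of finite order. So the Zariski closure of $\Gamma_1$ in their direct sum is semisimple. Every composition factor of $V_*\otimes\overline F$ is a representation of this closure, and so has determinant one. Extend the scalars of $V_*$ to a global field $F'$ over which all these factors are defined.

Call a sequence of probability measures $\sigma_i$ on a countable $\Gamma_1$-set \emph{almost invariant} if $\|\gamma\sigma_i-\sigma_i\|_1\to0$ for each $\gamma\in\Gamma_1$. This property survives equivariant maps, products, and conditioning on invariant sets of mass bounded below.

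\textbf{Claim:} For each $F'[\Gamma_1]$-submodule $V$ of $V_*$, there is no almost invariant sequence on the lines of $V$ which are not fixed by $\Gamma_1$.

Argue by induction on the dimension. Suppose that $\sigma_i$ is such a sequence, and let $U$ be a maximal proper submodule of $V$. By induction the mass of the lines in $U$ tends to zero, so they may be discarded.

Suppose first that $\dim_{F'}V/U\geq2$. By connectedness, $\Gamma_1$ acts strongly irreducibly on $V/U$ over every extension of $F'$. Its image is infinite and finitely generated, so it is unbounded at some place of $F'$. A weak limit of the images of $\sigma_i$, on the projective space over that completion, contradicts Lemma \ref{lem:Furst}(a).

Otherwise $V/U$ is trivial, and $\sigma_i$ may be viewed as a measure on an invariant affine hyperplane parallel to $U$. Let $y,y'$ be independent with law $\sigma_i$, and let $U_0$ be the space of fixed vectors in $U$. Fixed lines lie in $U_0$, as one-dimensional composition factors are trivial. The laws of $y-y'$ are almost invariant, so by induction $y-y'\in U_0$ with probability tending to one. Thus some coset $y_i+U_0$ has mass tending to one, and it is $\Gamma_1$-invariant for large $i$. The homomorphism $\gamma\mapsto\gamma y_i-y_i\in U_0$ has finite image, since $\Gamma_1$ is finitely generated and $pU_0=0$. By connectedness it is zero. So the coset consists of fixed vectors, a contradiction. This proves the claim.

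Let $\mathcal W$ be the set of affine $F$-subspaces of $E$ with infinite $\Gamma$-orbit. Convolution by $\mu$ has spectral radius less than one on $\ell^2(\mathcal W)$. Otherwise it has approximate unit eigenvectors $\phi_i$ for an eigenvalue of modulus one, and $|\phi_i|^2$ is almost invariant by uniform convexity. Hence
\begin{equation}\label{eq:gap}
\mu^{*n}\{g:gW'=W\}\leq Ce^{-cn}\qquad(W,W'\in\mathcal W).
\end{equation}

A subgroup of finite index in $\Gamma$ spans $E$ affinely, because the differences of its elements span a nonzero two-sided ideal. So every proper affine subspace $W$ which meets $\Gamma$ lies in $\mathcal W$. For $j<\dim_FE$, let $P_j(n)$ be the supremum of $\mu^{*n}(W)$ over $W$ of $F$-dimension at most $j$, and put $P_{-1}=0$. Take independent $g,g'$ with law $\mu^{*n}$ and $h$ with law $\mu^{*n'}$. By Cauchy--Schwarz and \eqref{eq:gap},
$$P_j(n+n')^2\leq\sup_W\mathbb P(h\in g^{-1}W\cap g'^{-1}W)\leq Ce^{-cn}+P_{j-1}(n').$$
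The lemma follows by induction on $j$.
\end{proof}

\begin{lemma}\label{lem:drift}
There are $\alpha,c,C>0$ such that, for $g$ with law $\mu^{*n}$,
\begin{align}
\mathbb E\|\rho(g)y\|^{-\alpha}&\leq Ce^{-cn}\|y\|^{-\alpha}&&(0\neq y\in K^N),\label{eq:drift1}\\
\mathbb E\|\rho(g)y\|^{-\alpha}&\leq Ce^{-cn}\|y\|^{-\alpha}+C&&(0\neq y\in\T^N).\label{eq:drift2}
\end{align}
\end{lemma}

\begin{proof}
The atoms of $\mu^{*n}$ are exponentially small by Lemma \ref{lem:escape}, and $M_N(\OO)$ has $q^{N^2h}$ elements of degree less than $h$. So the top Lyapunov exponent of $\rho$ is positive. Since $Z\otimes_kK$ is a field, $E\otimes_kK$ is simple, and $K^N$ is a direct sum of isomorphic irreducible modules. Lemma \ref{lem:Furst}(b) now gives $n_0$ such that $\mathbb E\log(\|\rho(g)y\|/\|y\|)\geq1$ at time $n_0$, for all nonzero $y\in K^N$. By Taylor expansion and the exponential moment, for small $\alpha$ there is $\kappa<1$ with
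$$\mathbb E\|\rho(g)y\|^{-\alpha}\leq\kappa\|y\|^{-\alpha}$$
at time $n_0$. Iteration gives \eqref{eq:drift1}.

On $\T^N$, the norm of $\rho(g)y$ may be computed on the smallest lift of $y$ whenever $\|\rho(g)\|\|y\|<1$. In all cases it is at least $\|y\|/\|\rho(g)^{-1}\|$. So the last inequality holds with $(1+\kappa)/2$ in place of $\kappa$ when $\|y\|$ is small enough, and its left side is bounded otherwise. Iteration gives \eqref{eq:drift2}.
\end{proof}

\begin{lemma}\label{lem:grow}
There are $r,c,C>0$ with the following property for large $\ell$. If $g_1,\dots,g_r$ are independent with law $\mu^{*\ell}$, then with probability at least $1-e^{-\ell/2}$,
$$\Lambda_hg_1+\dots+\Lambda_hg_r\supseteq\Lambda_{h+\lfloor c\ell\rfloor}\quad\text{for all }h\geq C\ell.$$
\end{lemma}

\begin{proof}
Choose an integer $C_1$ with $\|\rho(g)^{\pm1}\|\leq q^{C_1\ell}$ for all $\ell$-short $g$. By \eqref{eq:drift1}, there are $c,c'>0$ such that each unit vector $y\in K^N$ satisfies $\|\rho(g_i)y\|\leq q^{c\ell}$ with probability at most $e^{-c'\ell}$. The unit sphere is covered by $q^{NC_1\ell}$ balls of radius $q^{-C_1\ell}$. Take $r$ large and apply the union bound to their centres. With the stated probability, all the $g_i$ are $\ell$-short and
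\begin{equation}\label{eq:max}
\max_i\|\rho(g_i)y\|\geq q^{c\ell}\|y\|\quad\text{for all }y\in K^N.
\end{equation}

Let $h\geq2C_1\ell$ and identify $\Lambda$ with $\OO^N$. If $y\in\T^N$ annihilates every $\Lambda_hg_i$, then $\|\rho(g_i)y\|<q^{-h}$ for all $i$. In particular $\|y\|<q^{-C_1\ell}$, so these norms may be computed on the smallest lift of $y$. Now \eqref{eq:max} gives $\|y\|<q^{-h-c\ell}$, and the inclusion follows by duality.
\end{proof}

\subsection{Application of the ratio set argument}

The results so far show that a subspace of frequencies which grows slowly under the walk nearly contains a large set of the form $v\Lambda_h$. Write $\deg V$ for the largest degree of an element of $V$.

\begin{application}\label{app}
There is $\beta>0$ such that for every $C_1$ there is $C_2$ with the following property for large $\ell$. Let $A$ be a set of $\ell$-short elements with $\mu^{*\ell}(A)\geq e^{-\beta\ell}$, and let $g'$ be $\ell$-short. Let $V\subseteq\OO^d$ be a finite subspace with $\dim V\geq C_2\ell$ and
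$$\dim(Vg+Vg')\leq\dim V+C_1\ell\quad\text{for all }g\in A.$$
Then there are $h\geq(\dim V)/C_2$ and a nonzero $v\in\OO^d$, with $\deg v\leq\deg V+\ell$, such that
$$\dim(V+v\Lambda_h)\leq\dim V+C_2\ell.$$
\end{application}

\begin{proof}
For $\xi\in E$ put $\omega(\xi)=\dim(V+V\xi)-\dim V$. Then
\begin{equation}\label{eq:omega}
\omega(\xi\pm\eta)\leq\omega(\xi)+\omega(\eta),\qquad\omega(\xi\eta)\leq\omega(\xi)+\omega(\eta),\qquad\omega(\xi^{-1})=\omega(\xi),
\end{equation}
the last for invertible $\xi$. By hypothesis $\omega\leq C_1\ell$ on $A'=Ag'^{-1}$.

Take $\beta\leq\beta_k/2$. By Lemma \ref{lem:escape}, $A'$ spans $E$ over $k$. So all but one of the variables of the polynomial in Lemma \ref{lem:central} can be fixed in $A'$ so as to leave a nonzero $Z$-linear map $\phi:E\to Z$. Put $B=\phi(A')$. By \eqref{eq:omega}, $\omega\leq C\ell$ on $B$.

The elements of $B$ are matrices over $\OO$ of degree $O(\ell)$. Thus $B\subseteq L(C'\ell)$, where $C'$ depends only on $\mu$. The fibres of $\phi$ are proper affine $k$-subspaces, so $|B|\geq e^{\beta_k\ell/3}$. By Lemma \ref{lem:subfields}, the field $Z'$ generated by $B$ contains a field $F$ from a finite list which does not depend on $\beta$ or $C_1$. Require also that $\beta\leq\beta_F/2$ for each $F$ in this list. Since $A$ lies in the $F$-subspace $\phi^{-1}(Z')g'$, Lemma \ref{lem:escape} forces $Z'=Z$.

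By Cramer's rule, each $\xi\in\Lambda_\ell$ is a combination of $N$ elements of $A'$, whose coefficients are ratios of polynomials of degree $O(\ell)$. Lemma \ref{lem:field}, with $\ell$ replaced by a constant multiple, shows that these polynomials have bounded complexity. Therefore \eqref{eq:omega} gives
$$\omega(\xi)\leq C\ell\quad\text{for all }\xi\in\Lambda_\ell.$$

Now $\omega(\xi)$ is the rank of the map $V\to\OO^d/V$ induced by $\xi$. Lemma \ref{lem:Flanders} yields $V'\subseteq V$ of codimension at most $C\ell$ with
\begin{equation}\label{eq:compress}
\dim(V+V'\Lambda_\ell)\leq\dim V+C\ell,
\end{equation}
where a product of subspaces means the span of the products.

The $\F_q$-spaces $U_i=V'\OO_i$, for $1\leq i\leq\ell$, lie between $V'$ and $V'\Lambda_\ell$. They satisfy $U_{i+1}=U_i+tU_i$. By \eqref{eq:compress}, one of them, say $U$, has $\dim(U+tU)\leq\dim U+C_3$ for a constant $C_3\geq1$. For $v\in U$, each successive condition $tv\in U$, $t^2v\in U,\dots$ lowers the dimension by at most $C_3$. So some nonzero $v$ has $v\OO_h\subseteq U$ with $h=\lfloor(\dim U)/C_3\rfloor$. Then $v\Lambda_h\subseteq V'\Lambda_\ell$, and \eqref{eq:compress} completes the proof.
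\end{proof}

\subsection{Four steps}

For a finite subspace $V\subseteq\OO^d$, let $b_j(V)$ be the largest $\nu_j$-measure of a coset of $V^\perp$. Splitting a coset into smaller ones gives
\begin{equation}\label{eq:split}
b_j(V')\geq p^{\dim V-\dim(V+V')}\,b_j(V).
\end{equation}
Suppose that $b_j(V)\geq\tau$, and let $g_1,\dots,g_r$ be independent with law $\mu^{*\ell}$, where $\ell\leq j$. Then
\begin{equation}\label{eq:holder}
\mathbb P\bigl(b_{j-\ell}(Vg_1+\dots+Vg_r)\geq\tau^r/2\bigr)\geq\tau^r/2.
\end{equation}
Indeed, let $Y$ be a coset of $V^\perp$ with $\nu_j(Y)\geq\tau$. H\"older's inequality gives $\mathbb E\,\nu_{j-\ell}(\bigcap_ig_i^{-1}Y)\geq\tau^r$, and the intersection is empty or a coset of $(\sum_iVg_i)^\perp$.

Assume now the hypotheses of Theorem \ref{thm:full}. Choose, in this order, large integers $s$ and $J$ and small positive numbers $\epsilon_0$ and $\epsilon$. The constants $c,C,C_i$ in the four steps do not depend on these choices. Let $m$ be the least multiple of $J$ with
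$$m\geq\epsilon^{-1}\log(\|a\|/\delta),$$
and put $\ell=m/J$. Since $\delta<1/2$, making $\epsilon$ small makes $m$ and $\ell$ as large as required. By the choice of the constant in the theorem, $n/m$ may also be assumed as large as required.

\medskip
\textbf{Step 1: A subspace of frequencies.} Let $\nu=\nu_{n-m}$. Then $\widehat{\nu_n}(a)=\int\widehat\nu(ag)\,d\mu^{*m}(g)$. So the $m$-short $g$ with $|\widehat\nu(ag)|\geq\delta/2$ have mass at least $\delta/4$, and they satisfy $\deg(ag)<C_4m$. Put $\delta_0=\delta/2$, $\delta_{i+1}=\delta_i^2/2$ and
$$S_i=\{u\in\OO^d:\deg u<C_4m,\ |\widehat\nu(u)|\geq\delta_i\}.$$
Lemma \ref{lem:escape}, applied to the fibres of $g\mapsto ag$, gives $|S_0|\geq e^{cm}$. The sets $S_i$ increase and have size at most $e^{Cm}$. Hence $|S_{i+1}|\leq e^{\epsilon_0m}|S_i|$ for some $i\leq C/\epsilon_0$. For $\epsilon$ small enough, $\delta_{i+1}\geq e^{-\epsilon_0m}$. By Cauchy--Schwarz,
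$$\delta_i^2|S_i|^2\leq\Bigl(\sum_{u\in S_i}|\widehat\nu(u)|\Bigr)^2\leq\sum_{u,u'\in S_i}|\widehat\nu(u-u')|.$$
So $u-u'\in S_{i+1}$ for at least $\delta_{i+1}|S_i|^2$ pairs.

Lemma \ref{lem:PFR} gives a subspace $V_0$ and a coset $u_0+V_0$ in which $S_i$ has density at least $e^{-C\epsilon_0m}$. Moreover $\dim V_0\geq cm$ and $\deg V_0<C_4m$. The mean of $|\widehat\nu|^2$ on this coset is at most $(\nu\times\nu)\{(y,y'):y-y'\in V_0^\perp\}$. Therefore
$$b_{n-m}(V_0)\geq\tau_0:=e^{-C\epsilon_0m}.$$

Steps 2 and 3 apply \eqref{eq:holder} at most $J+s$ times, starting from $\tau_0$. Choose $\epsilon_0$ so small that all the resulting lower bounds exceed $e^{-\theta\ell}$, where $\theta=\min\{\beta,1\}/4$ and $\beta$ comes from Application \ref{app}.

\medskip
\textbf{Step 2: Slow growth.} Suppose that $V_j$ has been chosen with $b_{n-m-j\ell}(V_j)\geq\tau_j$. Put $\tau_{j+1}=\tau_j^2/2$, and call a pair $(g,g')$ of $\ell$-short elements \emph{good} if
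$$b_{n-m-(j+1)\ell}(V_jg+V_jg')\geq\tau_{j+1}.$$
By \eqref{eq:holder}, the good pairs have probability at least $\tau_{j+1}-2e^{-\ell}\geq e^{-\beta\ell}$. Let $V_{j+1}=V_jg+V_jg'$, for a good pair which maximises the dimension.

For $j\leq J$ one has $\deg V_j\leq Cm$, and so $cm\leq\dim V_j\leq Cm$. Thus $\dim V_{j+1}\leq\dim V_j+C\ell$ for some $j<J$. Fix this $j$, and fix $g'$ such that the set $A$ of $g$ with $(g,g')$ good has mass at least $e^{-\beta\ell}$. By maximality, Application \ref{app} applies to $V_j$ once $J$ is large. It gives $v\neq0$ and $h$ with
\begin{equation}\label{eq:v}
\deg v\leq Cm,\qquad h\geq cm,\qquad\dim(V_j+v\Lambda_h)-\dim V_j\leq C_5\ell.
\end{equation}

\medskip
\textbf{Step 3: Increasing $h$ with $v$ fixed.} Let $\ell'=\lfloor c'm\rfloor$, where the constant $c'\leq1$ is small enough for Lemma \ref{lem:grow} to apply to $h$ at time $\ell'$. For large $J$ one has $\ell'\geq\ell$. So there is a tuple $g_1,\dots,g_r$ which lies in the event of \eqref{eq:holder} and satisfies the conclusion of Lemma \ref{lem:grow}, both at time $\ell'$.

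Replace $V_j$ by $\sum_iV_jg_i$, and $h$ by $h+\lfloor c\ell'\rfloor$. This multiplies the last bound in \eqref{eq:v} by at most $r$. Do this $s$ times, having chosen $J\geq C_5r^s$, so that the final bound is at most $m$. By \eqref{eq:split}, there are $H\geq csm$ and $n'\geq n-(s+2)m$ with
$$b_{n'}(v\Lambda_H)\geq e^{-C_6m}.$$
Since $(v\Lambda_H)^\perp=\{y:\|\pi_v(y)\|<q^{-H}\}$, this has the following meaning. At time $n'$, the walk on $\T^N$ started at $\pi_v(x)$ lies in some ball $Y$ of radius $q^{-H}$ with probability at least $e^{-C_6m}$.

\medskip
\textbf{Step 4: Finding a denominator.} Put $\ell''=C_7m$ and $n''=n'-\ell''$, where $C_7$ is a large integer. With probability at least $e^{-C_6m}/2$, the position $y$ of this walk at time $n''$ satisfies
$$\mu^{*\ell''}\{g:\rho(g)y\in Y\}\geq e^{-C_6m}/2.$$
By Lemma \ref{lem:escape} and the choice of $C_7$, this set contains $\ell''$-short elements $g_0,\dots,g_N$ which span $E$ affinely over $k$. Cramer's rule gives polynomials $Q\neq0$ and $Q_1,\dots,Q_N$, of degree at most $Cm$, with
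$$Q\cdot1=\sum_{i=1}^NQ_i(g_i-g_0).$$
Hence $\|Qy\|\leq e^{Cm}q^{-H}$. There are at most $e^{Cm}$ possibilities for $Q$, so a single $Q$ has this property with probability at least $e^{-Cm}$.

If $\pi_{Qv}(x)=0$ there is nothing more to prove. Otherwise, \eqref{eq:drift2} for the walk started at $\pi_{Qv}(x)=Q\pi_v(x)$ gives
$$e^{-Cm}q^{\alpha H}\leq C_8e^{-cn''}\|\pi_{Qv}(x)\|^{-\alpha}+C_8.$$
Since $H\geq csm$, the left side exceeds $2C_8$ if $s$ was chosen large enough. Also $n''\geq n/2$. It follows that
$$\|\pi_{Qv}(x)\|\leq e^{-cn/(2\alpha)},\qquad\deg(Qv)\leq Cm.$$
This proves Theorem \ref{thm:full}, and with it Theorem \ref{thm:quant}. \hfill\qedsymbol

\section{Proof of Theorem \ref{thm:main}}

\subsection{Full groups}

\begin{lemma}\label{lem:limit}
Let $\Gamma$ and $\mu$ be as in Section 3, and let $x\in X$. There are a $\Gamma$-invariant closed subgroup $H$ and an $\OO$-torsion point $x_0\in x+H$ such that $\frac1n\sum_{j<n}\nu_j$ converges to the average $m_x$ of the Haar measures on the cosets $y+H$, $y\in\Gamma x_0$. The group $H$ is trivial or infinite.
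\end{lemma}

\begin{proof}
Let $M$ be the set of $v\in\OO^d$ for which $\pi_v(x)$ is $\OO$-torsion. This is a right $\Lambda$-submodule, and $\OO^d/M$ is torsion-free, hence free, over $\OO$. So $H=M^\perp$ is isomorphic to a power of $\T$. Some nonzero $D\in\OO$ has $Dx\in H$. Since $DH=H$, one can write $x=x_0+x_1$ with $Dx_0=0$ and $x_1\in H$. The orbit $\Gamma x_0$ is finite.

The walk started at $x_1$ equidistributes in $H$. To see this, assume that $H\neq0$. As $E$ is simple, it acts faithfully on $(\OO^d/M)\otimes k$, so $\Gamma$ is full as a group acting on $H$. By the definition of $M$, no nonzero $v\in\OO^d/M$ has $v\Lambda x_1=0$. For fixed $a$ and $\delta$, only finitely many $v$ can occur in Theorem \ref{thm:full}. So every non-trivial Fourier coefficient tends to zero.

Now take any weak limit of the Ces\`aro averages of the walk on $\Gamma x_0\times H$ started at $(x_0,x_1)$. It is stationary and projects to Haar measure on $H$. So it has a bounded density with respect to the product of the uniform and Haar measures. This density is $\Gamma$-invariant, by strict convexity of $L^2$. A subgroup of finite index in $\Gamma$ spans $E$ affinely, so it fixes no non-trivial character of $H$. All such subgroups therefore act ergodically on $H$, and the density is constant. Adding the two coordinates gives the result.
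\end{proof}

\subsection{Passing to the trace field}

Let $\Gamma$ now be as in Theorem \ref{thm:main}.

\begin{lemma}\label{lem:descent}
There are a normal subgroup $\Gamma_0$ of finite index in $\Gamma$, and a structure on $\OO^d$ of a free module of finite rank over a polynomial ring $\F_p[u]$, for which $\Gamma_0$ acts linearly and is full.
\end{lemma}

\begin{proof}
Choose $\Gamma_1$ of finite index whose $k$-span $E_1$ has the least dimension. Then all subgroups of finite index in $\Gamma_1$ span $E_1$. The algebra $E_1\otimes_kK$ acts faithfully and irreducibly on $K^d$, so it is simple. Thus $E_1$ is simple, and its centre $Z_1$ has a single place $\infty$ above the infinite place of $k$. Write $\dim_{Z_1}E_1=d_0^2$.

The group $\Gamma_1$ is infinite, because $d\geq2$, and its reduced norms are roots of unity. So $d_0\geq2$, and $\Gamma_1$ is not virtually solvable by the Lie--Kolchin theorem. By the Tits alternative \cite{Ti} it contains a non-abelian free group. Hence there is $c>0$ such that each subgroup $\Gamma'$ of finite index in $\Gamma_1$ has at least $e^{c\ell}$ elements of degree at most $\ell$, once $\ell$ is large in terms of $\Gamma'$.

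An element $\gamma$ is determined by the reduced traces of the $\gamma\gamma_i$, where $(\gamma_i)$ is a $Z_1$-basis of $E_1$ in $\Gamma'$. So the field generated by the reduced traces of $\Gamma'$ contains at least $e^{c\ell/d_0^2}$ elements of $L(C\ell)\subseteq Z_1$, with $C$ independent of $\Gamma'$. By Lemma \ref{lem:subfields}, its index in $Z_1$ is bounded independently of $\Gamma'$. Choose $\Gamma_0\subseteq\Gamma_1$, normal and of finite index in $\Gamma$, whose trace field $Z$ has the largest index. All subgroups of finite index in $\Gamma_0$ then have trace field $Z$. By Lemma \ref{lem:form}, they all span the same central simple $Z$-algebra, over each subfield of finite index in $Z$.

Let $\OO'$ be the integral closure of $\OO$ in $Z_1$. The order $Z_1\cap M_d(\OO)$ has finite index in $\OO'$, and $Z\cap\OO'$ is infinite. So this order contains a nonconstant $u\in Z$. The only pole of $u$ is $\infty$, so $\OO'$ is finite over $\F_p[u]$. The same is then true of the order, and of $\OO^d$. Since $\OO^d$ is torsion-free over $\F_p[u]$, it is free. The previous paragraph shows that $\Gamma_0$ is full.
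\end{proof}

As $X$ is the dual of the abstract group $\OO^d$, Lemma \ref{lem:descent} presents it as a torus over $\F_p[u]$. Let $g_1,g_2,\dots$ be independent with law $\mu$. Let $\mu_0$ be the law of $g_1\cdots g_T$, where $T\geq1$ is the first time at which this product lies in $\Gamma_0$. The return time of a finite Markov chain has an exponential tail, so $\mu_0$ has a finite exponential moment for the word length.

The support of $\mu_0$ generates $\Gamma_0$. Indeed, let $\Gamma^+$ be the monoid generated by the support of $\mu$; it maps onto $\Gamma/\Gamma_0$. The group $\Delta$ generated by the support of $\mu_0$ contains $\Gamma^+\cap\Gamma_0$. For $\gamma,g\in\Gamma^+$, choose $\gamma',\eta\in\Gamma^+$ with $\gamma'\in\Gamma_0\gamma g^{-1}$ and $\gamma\eta\in\Gamma_0$. Then
$$\gamma g^{-1}=(\gamma\eta)(\gamma'g\eta)^{-1}\gamma'\in\Delta\Gamma^+.$$
So $\Gamma=\Delta\Gamma^+$, whence $\Delta=\Gamma_0$.

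Lemma \ref{lem:limit} therefore applies to $\mu_0$. The closure of $\Gamma_0x$ is the support $\Gamma_0x_0+H$ of $m_x$. The closure of $\Gamma x$ is a finite union of images of this set, which proves (ii).

Let $\nu$ be stationary for $\mu$. Optional stopping for the bounded martingale $g_1\cdots g_n\nu$ shows that $\nu$ is stationary for $\mu_0$. Hence
\begin{equation}\label{eq:decomp}
\nu=\int m_x\,d\nu(x),
\end{equation}
and $\nu$ is $\Gamma_0$-invariant. The map $\gamma\mapsto\gamma\nu$ is then $\mu$-harmonic on the finite group $\Gamma/\Gamma_0$, so it is constant. Thus $\nu$ is $\Gamma$-invariant, and \eqref{eq:decomp} remains true with $m_x$ replaced by its average over $\Gamma/\Gamma_0$. An ergodic $\nu$ is extremal, so it equals one of these averages. This proves (i).

Suppose that no subgroup of finite index preserves an infinite proper closed subgroup. Then $H=X$ unless $x$ is one of the countably many torsion points. By \eqref{eq:decomp}, every non-atomic stationary measure is Haar measure. Conversely, let $H$ be an infinite proper closed subgroup preserved by a subgroup of finite index. Its annihilator is infinite by strong irreducibility, so $H$ is a null set. The average of the Haar measures on the finitely many images of $H$ under $\Gamma$ is invariant, non-atomic and singular. This proves (iii). \hfill\qedsymbol

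\begin{thebibliography}{99}
\bibitem{BSZ} C. Bachoc, O. Serra and G. Z\'emor, Revisiting Kneser's theorem for field extensions, \emph{Combinatorica} 38 (2018).
\bibitem{BB} O. Becker and E. Breuillard, Uniform expansion in finite groups of Lie type, arXiv:2608.00755.
\bibitem{BQ} Y. Benoist and J.-F. Quint, Mesures stationnaires et ferm\'es invariants des espaces homog\`enes, \emph{Ann. of Math.} 174 (2011).
\bibitem{BQbook} Y. Benoist and J.-F. Quint, \emph{Random Walks on Reductive Groups}, Springer, 2016.
\bibitem{Bl} T. F. Bloom, A polynomial Freiman--Ruzsa inverse theorem for function fields, arXiv:2501.11580.
\bibitem{BFLM} J. Bourgain, A. Furman, E. Lindenstrauss and S. Mozes, Stationary measures and equidistribution for orbits of nonabelian semigroups on the torus, \emph{J. Amer. Math. Soc.} 24 (2011).
\bibitem{BGK} J. Bourgain, A. Glibichuk and S. Konyagin, Estimates for the number of sums and products and for exponential sums in fields of prime order, \emph{J. London Math. Soc.} 73 (2006).
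\bibitem{BKT} J. Bourgain, N. Katz and T. Tao, A sum-product estimate in finite fields, and applications, \emph{Geom. Funct. Anal.} 14 (2004).
\bibitem{Br} H. Bradford, Expansion, random walks and sieving in $SL_2(\F_p[t])$, arXiv:1501.03199.
\bibitem{DKSS} Z. Dvir, S. Kopparty, S. Saraf and M. Sudan, Extensions to the method of multiplicities, with applications to Kakeya sets and mergers, \emph{SIAM J. Comput.} 42 (2013).
\bibitem{Ei} M. Einsiedler, Invariant subsets and invariant measures for irreducible actions on zero-dimensional groups, \emph{Bull. London Math. Soc.} 36 (2004).
\bibitem{ELM} M. Einsiedler, E. Lindenstrauss and A. Mohammadi, Diagonal actions in positive characteristic, \emph{Duke Math. J.} 169 (2020).
\bibitem{Fl} H. Flanders, On spaces of linear transformations with bounded rank, \emph{J. London Math. Soc.} 37 (1962).
\bibitem{Fu1} H. Furstenberg, Noncommuting random products, \emph{Trans. Amer. Math. Soc.} 108 (1963).
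\bibitem{Fu2} H. Furstenberg, Stiffness of group actions, in \emph{Lie Groups and Ergodic Theory (Mumbai, 1996)}, Tata Institute, 1998.
\bibitem{GGMT} W. T. Gowers, B. Green, F. Manners and T. Tao, Marton's conjecture in abelian groups with bounded torsion, arXiv:2404.02244.
\bibitem{GS} Y. Guivarc'h and A. N. Starkov, Orbits of linear group actions, random walks on homogeneous spaces and toral automorphisms, \emph{Ergodic Theory Dynam. Systems} 24 (2004).
\bibitem{HS} W. He and N. de Saxc\'e, Linear random walks on the torus, \emph{Duke Math. J.} 171 (2022).
\bibitem{HS2} W. He and N. de Saxc\'e, Semisimple random walks on the torus, arXiv preprint, 2022.
\bibitem{KS} N. H. Katz and C.-Y. Shen, Garaev's inequality in finite fields not of prime order, \emph{Online J. Anal. Comb.} 3 (2008).
\bibitem{LS} B. Longo and A. Salehi Golsefidy, Towards super-approximation in positive characteristic, arXiv:1908.07014.
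\bibitem{Mu} R. Muchnik, Semigroup actions on $\T^n$, \emph{Geom. Dedicata} 110 (2005).
\bibitem{RN} O. Roche-Newton, An improved sum-product estimate for general finite fields, arXiv preprint, January 2011.
\bibitem{Ro} L. H. Rowen, \emph{Polynomial Identities in Ring Theory}, Academic Press, 1980.
\bibitem{TV} T. Tao and V. Vu, \emph{Additive Combinatorics}, Cambridge University Press, 2006.
\bibitem{Ti} J. Tits, Free subgroups in linear groups, \emph{J. Algebra} 20 (1972).
\end{thebibliography}

\end{document}
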